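\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\pp}{\mathbf{p}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}

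\begin{document}

\title[Filtrations and the dot action]{A filtration on the cohomology rings of regular semisimple Hessenberg varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harada, Horiguchi, Murai, Precup and Tymoczko filtered the rational cohomology ring of a regular nilpotent Hessenberg variety in $GL(n,\C)/B$ so that the graded pieces come from Hessenberg varieties in $GL(n-1,\C)/B$. They asked for a regular semisimple analogue compatible with the dot action, and for a geometric interpretation. We give both, with integer coefficients and for every Hessenberg function. The terms of our filtration are the cohomology rings of a chain of smooth projective varieties. Each graded piece is cut out by explicit congruences from a product of $n$ copies of a term of the filtration for $GL(n-1,\C)/B$. There are two applications. First, taking invariants gives the corresponding theorem over $\Q$ for every regular matrix, with the original filtration as the nilpotent case. Second, we compute the graded characters and show that, when degrees are forgotten, every graded piece is rationally a sum of Young permutation modules. This refines Hikita's theorem.
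\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given an $n\times n$ matrix $X$ and a Hessenberg function $h$, the Hessenberg variety $\Hess(X,h)$ consists of the full flags $V_\bullet$ in $\C^n$ with $XV_a\subset V_{h(a)}$ for all $a$ \cite{DPS}. Two much-studied cases are those of a regular nilpotent matrix $\mathsf N$ and a regular semisimple matrix $\mathsf S$. The cohomology of $\Hess(\mathsf S,h)$ carries Tymoczko's dot action of $\Sym_n$ \cite{Ty}, and over $\Q$ its invariant subring is the cohomology of $\Hess(\mathsf N,h)$ \cite{AHHM}.

Harada, Horiguchi, Murai, Precup and Tymoczko \cite[Theorem 3.6]{HHMPT} constructed rings $\A_s^h$, beginning with $\A_1^h=H^*(\Hess(\mathsf N,h);\Q)$, and exact sequences
\begin{equation}\label{eq:old}
0\to \A_{s+1}^h\xrightarrow{\times x_s}\A_s^h\to \A_{r_s}^{h^{(s)}}\to 0.
\end{equation}
Here $h^{(s)}$ is obtained from $h$ by deleting row and column $s$, and $r_s=\min\{a\mid h(a)\ge s\}$. In their introduction they ask whether $H^*(\Hess(\mathsf S,h))$ has an analogous filtration compatible with the dot action, and what \eqref{eq:old} means geometrically.

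Our main result, Theorem~\ref{thm:main}, answers both questions over $\Z$. Let $\Y_s\subset\Hess(\mathsf S,h)$ be the locus where $V_{s-1}$ lies in the hyperplane of vectors with coordinate sum zero. We show that $\Y_s$ is smooth and that its cohomology ring $\B_s^h$ inherits the dot action. We then obtain $\Sym_n$-equivariant exact sequences
\begin{equation}\label{eq:new}
0\to \B_{s+1}^h\xrightarrow{\times x_s}\B_s^h\to \prod_{i=1}^n\B_{r_s}^{h^{(s)}},
\end{equation}
in which $\times x_s$ is a Gysin map. We determine the image of the last map exactly: it is defined by one congruence for each pair of factors. The invariant part of \eqref{eq:new} over $\Q$ is \eqref{eq:old}.

We comment on related work. Angarone, Commins, Karn, Murai and Rhoades \cite{ACKMR} extended sequences of the type \eqref{eq:old} to Solomon--Terao algebras of southwest arrangements. Like $\A_s^h$, these algebras are complete intersections generated by $x_1,\dots,x_n$. The rings $\B_s^h$ are in general not generated by these classes, so we use other methods. Our use of the decomposition theorem is modelled on that of Abreu and Nigro \cite{AN}, who applied it to the map $V_\bullet\mapsto V_1$. We also use the diagonal argument of Ellingsrud and Str{\o}mme \cite{ES}. Filtering equivariant classes by the positions of a set of labels, as in Lemmas~\ref{lem:theta} and~\ref{lem:Phi}, follows Guay-Paquet \cite{GP}; see also \cite{LPS}. Filtrations of that kind are in general stable only under a Young subgroup.

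There are two applications. Corollary~\ref{cor:regular} extends \eqref{eq:old} to all regular matrices. Theorem~\ref{thm:character} expands the characters of $\B_s^h$ and $\B_s^h/\B_{s+1}^h$ in complete symmetric functions, with weights that are positive for all $q>0$. For $s=1$ the first expansion is Hikita's formula \cite{Hi}, which settled the Stanley--Stembridge conjecture, and the second is the function studied by Huh, Hwang, Kim, Kim and Oh \cite{HHKKO}. Our proof uses neither result. We do not prove that the graded pieces are permutation modules in each cohomological degree separately; see Section~\ref{sec:further}.

\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$ and $M_\Q=M\otimes\Q$. Cohomology has integer coefficients unless others are shown.

A \textbf{Hessenberg function} is a weakly increasing map $h:[n]\to[n]$ with $h(a)\ge a$. Its graph $\Gamma$ has vertex set $[n]$ and an edge $a<b$ whenever $b\le h(a)$. These graphs are characterized by the following property:
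\begin{equation}\label{eq:clique}
\text{if $a<b$ is an edge, then any two of $a,a+1,\dots,b$ are adjacent.}
\end{equation}
Hence the subgraph induced on $C\subset[n]$, renumbered in order, is the graph of a Hessenberg function $h|_C$. Following \cite{HHMPT}, put
\[
h^{(s)}=h|_{[n]\setminus\{s\}},\qquad r_s=\min\{a\mid h(a)\ge s\},\qquad \mathsf p(h)=\min\{a\mid h(a)=a\}.
\]
The neighbours of $s$ are the $b\neq s$ with $r_s\le b\le h(s)$.

Fix $\mathsf S=\operatorname{diag}(\gamma_1,\dots,\gamma_n)$ with distinct entries, and let $\X=\Hess(\mathsf S,h)$. Let $e_1,\dots,e_n$ be the standard basis, $e_1^*,\dots,e_n^*$ its dual, and $T$ the diagonal torus. We recall some facts from \cite{DPS,Ty}.

The variety $\X$ is smooth, projective and equidimensional. Its $T$-fixed points are the flags $V_a=\langle e_{w(1)},\dots,e_{w(a)}\rangle$ for $w\in\Sym_n$. Restriction to these points identifies $H_T^*(\X)$ with the ring of functions $f:\Sym_n\to\Z[t]=\Z[t_1,\dots,t_n]$ such that
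\begin{equation}\label{eq:GKM}
f(w)\equiv f(w\cdot(a\,b))\pmod{t_{w(a)}-t_{w(b)}}\quad\text{for all edges $a<b$ of $\Gamma$}.
\end{equation}
We have $H^*(\X)=H_T^*(\X)/\langle t_1,\dots,t_n\rangle$. Signs are chosen so that $x_a=-c_1(V_a/V_{a-1})$ has values $x_a(w)=t_{w(a)}$. The \textbf{dot action} is $(uf)(w)=u\big(f(u^{-1}w)\big)$, where $u(t_i)=t_{u(i)}$. It is an action by ring automorphisms which fixes each $x_a$ and descends to $H^*(\X)$.

The intersections $C_w$ of $\X$ with the Schubert cells form an affine paving, as do its intersections $C^w$ with the opposite cells. In particular $H^*(\X)$ equals the Chow ring $A^*(\X)$. The tangent weights at $w$ are, up to sign, the $t_{w(a)}-t_{w(b)}$ for the edges $a<b$. Those with $w(a)>w(b)$ belong to $C_w$, and the others to $C^w$. Let $\epsilon_w$ be the product of the former. A \textbf{flow-up class} at $w$ is an equivariant class supported on the Bruhat interval $\{v\ge w\}$ with value $\pm\epsilon_w$ at $w$. An example is $\sigma_w=[\overline{C^w}]$.

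For $\U\subset\Sym_n$, let $H(\U)\subset H^*(\X)$ be the image of the equivariant classes supported on $\U$. Then $uH(\U)=H(u\U)$. Upper and lower sets refer to the Bruhat order.

\begin{lemma}\label{lem:flow}
\begin{enumerate}
\item A function satisfying \eqref{eq:GKM} on a lower set extends to an element of $H_T^*(\X)$.
\item If $\U$ is an upper set, any choice of flow-up classes at the $w\in\U$ is a $\Z[t]$-basis of the classes supported on $\U$, and gives a $\Z$-basis of $H(\U)$.
\item Suppose that $f$ and $g$ satisfy one of the congruences \eqref{eq:GKM}, that the values of $g$ there are prime to its modulus, and that $f/g$ has polynomial values. Then $f/g$ satisfies that congruence.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ is minimal in the support of $f$, then \eqref{eq:GKM} shows that $\epsilon_w$ divides $f(w)$. Subtract a multiple of a flow-up class at $w$ and repeat. This proves (1) and (2), and also explains why the description \eqref{eq:GKM} is valid over $\Z$. Part (3) holds because $\Z[t]/\langle t_i-t_j\rangle$ is a domain.
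\end{proof}

For $1\le s\le n+1$ and $i\in[n]$ define $G_{s,i}=H(\{w\mid w^{-1}(i)\ge s\})$ and
\[
Z_{s,i}=\{V_\bullet\in\X\mid e_i\in V_{s-1}\},\qquad Z^{s,i}=\{V_\bullet\in\X\mid V_{s-1}\subset\ker e_i^*\}.
\]
Identify $H_*(\X)$ with $H^*(\X)$ by Poincar\'e duality, and let $K_{s,i}$ be the image of $H_*(Z_{s,i})$.

\begin{lemma}\label{lem:G}
The group $K_{s,i}$ is a direct summand of $H^*(\X)$. The group $G_{s,i}$ equals each of the following: the image of $H_*(Z^{s,i})$, the orthogonal complement $K_{s,i}^\perp$, and the kernel of $H^*(\X)\to H^*(Z_{s,i})$.
\end{lemma}

\begin{proof}
Renumbering the coordinates, we may take $i=1$. Then $Z_{s,1}$ is the union of the $C_w$ with $w^{-1}(1)<s$, and $Z^{s,1}$ is the union of the $C^w$ over the upper set $w^{-1}(1)\ge s$. So $G_{s,1}$ is the image of $H_*(Z^{s,1})$, and $K_{s,1}$ and $G_{s,1}$ are direct summands of complementary ranks. They are orthogonal because the two varieties are disjoint, so $G_{s,1}=K_{s,1}^\perp$. Finally, $H^*(Z_{s,1})$ is dual to $H_*(Z_{s,1})$.
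\end{proof}

\section{Statement of the main theorem}

\begin{definition}
Let $\xi=e_1^*+\dots+e_n^*$. For $1\le s\le n+1$ set
\[
\Y_s=\{V_\bullet\in\X\mid V_{s-1}\subset\ker\xi\},\qquad \B_s^h=H^*(\X)/\Ann(x_1\cdots x_{s-1}).
\]
\end{definition}

The dot action descends to $\B_s^h$. By definition, multiplication by $x_s$ is an equivariant injection $\B_{s+1}^h\to\B_s^h$. Its cokernel is the ring $\B_s^h/\langle x_s\rangle$, which we denote by $\B_s^h/\B_{s+1}^h$. The problem is to identify these rings.

Fix $s\in[n]$ and write $r=r_s$. For $i\in[n]$ let
\[
\X_i=\{V_\bullet\in\X\mid V_{s-1}\subset\ker e_i^*,\ e_i\in V_s\}.
\]
Intersecting flags with $\ker e_i^*\cong\C^{n-1}$ identifies $\X_i$ with a regular semisimple Hessenberg variety for $h^{(s)}$. Its fixed points are the $w$ with $w(s)=i$. Since $r\le s$,
\[
\B_i':=H^*(\X_i)/\Ann(x_1\cdots x_{r-1})\cong\B_{r_s}^{h^{(s)}}.
\]
The ring $\prod_iH_T^*(\X_i)$ consists of the functions on $\Sym_n$ that satisfy \eqref{eq:GKM} for the edges not containing $s$. The formula for the dot action therefore defines an action on $\prod_i\B_i'$, in which $u$ maps $\B_i'$ to $\B_{u(i)}'$. It is induced from the dot action of $\Sym_{n-1}$ on $\B_{r_s}^{h^{(s)}}$. For $j\ne i$ define the ideal
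\[
J_{ij}=\big\{f\in\B_i'\ \big|\ x_1\cdots x_{r-1}f\text{ restricts to zero on }\{V_\bullet\in\X_i\mid e_j\in V_{h(s)}\}\big\}.
\]

\begin{theorem}\label{thm:main}
Let $h:[n]\to[n]$ be a Hessenberg function and let $s\in[n]$.
\begin{enumerate}
\item The variety $\Y_s$ is smooth and projective, of codimension $s-1$ in $\X$ if nonempty. Restriction induces a ring isomorphism $\B_s^h\cong H^*(\Y_s;\Z)$.
\item We have $\B_m^h=0$ for $m>\mathsf p(h)$. The maps in the $\Sym_n$-equivariant filtration
\[
0\to\B_{\mathsf p(h)}^h\xrightarrow{\times x_{\mathsf p(h)-1}}\cdots\xrightarrow{\times x_2}\B_2^h\xrightarrow{\times x_1}\B_1^h=H^*(\Hess(\mathsf S,h);\Z)
\]
are the Gysin maps of the inclusions $\Y_{s+1}\subset\Y_s$, and $\B_s^h/\B_{s+1}^h\cong H^*(\Y_s\setminus\Y_{s+1};\Z)$.
\item Restriction to $\X_1,\dots,\X_n$ induces an $\Sym_n$-equivariant isomorphism of graded rings
\[
\B_s^h/\B_{s+1}^h\ \cong\ \Big\{(f_1,\dots,f_n)\in\prod_{i=1}^n\B_i'\ \Big|\ f_i\equiv(i\,j)f_j \bmod J_{ij}\text{ for all }i\ne j\Big\}.
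\]
\end{enumerate}
\end{theorem}

\begin{example}
For $h=(2,3,\dots,n,n)$, the variety $\X$ is the permutohedral variety, and $V_a=\langle v,\mathsf Sv,\dots,\mathsf S^{a-1}v\rangle$ on its open orbit. Here $\Y_s$ is the wonderful model of the linear space $\xi(v)=\dots=\xi(\mathsf S^{s-2}v)=0$. So $\B_s^h$ is the Chow ring of the uniform matroid of rank $n-s+1$ on $[n]$.
\end{example}

\section{Proof of main theorem, part 1: the varieties $\Y_s$}

In this section $1\le s\le n+1$. Consider the vector bundle
\[
E=\{(V_\bullet,\eta)\in\X\times(\C^n)^*\mid \eta(V_{s-1})=0\}
\]
over $\X$ and the projective $T$-equivariant map $\pi:E\to(\C^n)^*$. The $T$-orbits in $(\C^n)^*$ are the sets $O_I$ of covectors with support $I\subset[n]$. The torus acts simply transitively on the open orbit $O_{[n]}$, which contains $\xi$. Thus
\begin{equation}\label{eq:open}
\pi^{-1}(O_{[n]})\cong T\times\Y_s,
\end{equation}
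where $\Y_s=\pi^{-1}(\xi)$ is the zero scheme of the section $\xi$ of $V_{s-1}^*$. It follows that this scheme is empty or smooth of codimension $s-1$ in $\X$, and that its class is $x_1\cdots x_{s-1}$. Let $\iota:\Y_s\to\X$ be the inclusion.

\begin{proposition}\label{prop:Y}
The group $H^*(\Y_s)$ is torsion-free, and $\iota^*$ is surjective with kernel $\sum_iK_{s,i}$. The Gysin map $\iota_*$ is injective with image
\begin{equation}\label{eq:intersection}
x_1\cdots x_{s-1}H^*(\X)=\bigcap_{i=1}^nG_{s,i}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:open}, restriction of Chow rings factors as
\[
A^*(\X)\cong A^*(E)\twoheadrightarrow A^*(T\times\Y_s)\cong A^*(\Y_s).
\]
Likewise $A^*(\X)\otimes A^*(\X)=A^*(\X\times\X)$ surjects onto $A^*(\Y_s\times\Y_s)$. So the diagonal of $\Y_s$ has class $\sum_k\iota^*\alpha_k\times\iota^*\beta_k$ for some $\alpha_k,\beta_k\in A^*(\X)$. Every $y$ in $A^*(\Y_s)$ or $H^*(\Y_s)$ then satisfies
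\[
y=\sum_k\Big(\int_{\Y_s}y\cdot\iota^*\alpha_k\Big)\iota^*\beta_k.
\]
Hence $H^*(\Y_s)$ is torsion-free, $\iota^*$ is surjective in cohomology, and $A^*(\Y_s)=H^*(\Y_s)$.

By the localization sequence, $\ker\iota^*$ is generated by the images of $A_*(D_i)$ in $A_*(E)$, where $D_i=\{\eta(e_i)=0\}$. Over $\X^\circ=\X\setminus Z_{s,i}$, the locus $D_i$ is a subbundle of corank one. Its Chow groups there are generated by the classes of $D_i|_W$ for subvarieties $W\subset\X^\circ$, and $D_i|_W$ is the divisor of the function $\eta(e_i)$ on $E|_W$. Thus $A_*(D_i)\to A_*(E|_{\X^\circ})$ is zero, so the image of $A_*(D_i)$ in $A^*(E)=H^*(\X)$ lies in $K_{s,i}$. Conversely $K_{s,i}\subset\ker\iota^*$, because $Z_{s,i}$ does not meet $\Y_s$.

The map $\iota_*$ is the transpose of $\iota^*$ for the two unimodular Poincar\'e pairings. It is therefore injective with image $(\sum_iK_{s,i})^\perp=\bigcap_iG_{s,i}$. Since $\iota_*\iota^*f=x_1\cdots x_{s-1}f$, we get \eqref{eq:intersection}.
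\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
As $\iota_*$ is injective, $\ker\iota^*=\Ann(x_1\cdots x_{s-1})$. This gives (1). The space $V_{\mathsf p(h)}$ is $\mathsf S$-stable, so it contains some $e_i$, and $\Y_m$ is empty for $m>\mathsf p(h)$. The Gysin image of $f|_{\Y_{s+1}}$ in $H^*(\Y_s)$ is $(x_sf)|_{\Y_s}$, since $\iota_*$ sends both to $x_1\cdots x_sf$. This Gysin map is injective, so the Gysin sequence identifies its cokernel with $H^*(\Y_s\setminus\Y_{s+1})$.
\end{proof}

We next determine the relative position of the $G_{s,i}$. The equivariant decomposition theorem \cite[Section 5]{BL} says that $R\pi_*\Q_E$ is, in the $T$-equivariant derived category, a sum of shifted intersection complexes of equivariant local systems on orbits. The stabilizers are connected and the orbit closures are linear spaces. Hence there are graded vector spaces $M_J$ with
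\begin{equation}\label{eq:decomposition}
R\pi_*\Q_E\cong\bigoplus_{J\subset[n]}M_J\otimes\Q_{\overline{O_J}}.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $g_1,\dots,g_n\in H^*(\X)$ satisfy $g_i-g_j\in(G_{s,i}+G_{s,j})_\Q$ for all $i\neq j$. Then some $g\in H^*(\X)$ satisfies $g-g_i\in G_{s,i}$ for all $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:decomposition}, $H^*(\X)_\Q=H^*(E)_\Q=\bigoplus_JM_J$, and restriction to $\pi^{-1}(e_i^*)=Z^{s,i}$ is the projection onto the summands with $i\in J$. Let $H^*(\X)_\Q=\bigoplus_JM_J^\vee$ be the Poincar\'e dual decomposition. Lemma~\ref{lem:G} gives $(G_{s,i})_\Q=\bigoplus_{J\ni i}M_J^\vee$. The hypothesis says that the $g_i$ with $i\notin J$ all have the same component in $M_J^\vee$. These common components, with $0$ for $J=[n]$, define a rational solution $g$.

The map $H^*(\X)\to\bigoplus_iH^*(\X)/G_{s,i}$ is the transpose of $\bigoplus_iK_{s,i}\to H^*(\X)$. The latter has torsion-free cokernel $H^*(\Y_s)$. A matrix and its transpose have the same elementary divisors, so the former also has torsion-free cokernel. Therefore an integral solution exists.
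\end{proof}

\section{Proof of main theorem, part 2: the graded pieces}

Fix $s\in[n]$ and $r=r_s$. We treat one label at a time, then two labels, and finally apply Lemma~\ref{lem:glue}.

\begin{lemma}\label{lem:theta}
There are surjections $\theta_i:G_{s,i}\to H^*(\X_i)$ with kernels $G_{s+1,i}$, such that $u\theta_i=\theta_{u(i)}u$ for $u\in\Sym_n$ and
\begin{equation}\label{eq:theta}
\theta_i(x_1\cdots x_{s-1}f)=x_1\cdots x_{r-1}f|_{\X_i}\qquad\text{for }f\in H^*(\X).
\end{equation}
For $w(s)=1$, the class $\theta_1(\sigma_w)$ is the image of a flow-up class of $\X_1$ at $w$.
\end{lemma}

\begin{proof}
Put $\delta=\prod_{a=r}^{s-1}(x_a-x_s)$, and let $g\in H_T^*(\X)$ be supported on $\{w^{-1}(i)\ge s\}$. If $w(s)=i$ and $r\le a<s$, then $g$ vanishes at $w\cdot(a\,s)$. Hence $\delta(w)$ divides $g(w)$, and $g/\delta$ is an element of $H_T^*(\X_i)$ by Lemma~\ref{lem:flow}(3).

The maps $g\mapsto g/\delta$ are $\Z[t]$-linear, commute with the dot action, and kill the classes supported on $\{w^{-1}(i)>s\}$. If $w(s)=1$, the factors of $\epsilon_w$ from edges containing $s$ multiply to $\delta(w)$. So $\sigma_w/\delta$ is a flow-up class of $\X_1$. By Lemma~\ref{lem:flow}(2), reduction modulo $t_1,\dots,t_n$ gives a surjection $\theta_1$ with the stated kernel. The dot action gives the same for every $i$. For \eqref{eq:theta}, take $g=\tilde f\prod_{a<s}(x_a-t_i)$ with $\tilde f$ a lift of $f$, and note that $x_s=t_i$ on $\X_i$.
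\end{proof}

Suppose $n\ge2$, and let $\tau=(1\,2)$. For $w\in\Sym_n$ write $a(w)=w^{-1}(1)$ and $b(w)=w^{-1}(2)$. Both $\min(a,b)$ and $\max(a,b)$ are weakly increasing in the Bruhat order. Therefore
\[
\U=\{w\mid\max(a,b)>s\}\cup\{w\mid\max(a,b)=s,\ \min(a,b)\ge r\}
\]
is a $\tau$-stable upper set. The space $N=(G_{s+1,1}+G_{s+1,2})_\Q$ is a $\tau$-stable subspace of $H(\U)_\Q$.

\begin{lemma}\label{lem:two}
\begin{enumerate}
\item If $b(w)>s$ and $b(w)>h(a(w))$, then $\sigma_w\in G_{s+1,2}$.
\item The transposition $\tau$ acts trivially on $H(\U)_\Q/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $V_\bullet\in C^w$. The spaces $V_a$ and $V_{b-1}$ have the same image in $\C^n/\langle e_3,\dots,e_n\rangle$, and this image is a line other than $\langle e_2\rangle$. It is $\mathsf S$-stable because $\mathsf SV_a\subset V_{b-1}$, so it is $\langle e_1\rangle$. Thus $V_s\subset V_{b-1}\subset\ker e_2^*$, and $\overline{C^w}\subset Z^{s+1,2}$.

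(2) Let $\U_m=\{w\in\U\mid a+b\ge m\}$, again a $\tau$-stable upper set. We claim that
\begin{equation}\label{eq:unipotent}
(1-\tau)\sigma_w\in H(\U_{m+1})_\Q+N\qquad\text{for $w\in\U$ with $a(w)+b(w)=m$}.
\end{equation}
This makes $\tau$ unipotent on $H(\U)_\Q/N$, and a unipotent involution over $\Q$ is trivial.

\smallskip\noindent\textbf{Case (i):} $a(w)$ and $b(w)$ are not adjacent in $\Gamma$. Then $\max(a,b)>s$. If $a>s$, then $\sigma_w\in G_{s+1,1}$. Otherwise $a\le s<b$ and $b>h(a)$, so (1) applies. In both cases $\sigma_w\in N$.

\smallskip\noindent\textbf{Case (ii):} $a(w)$ and $b(w)$ are adjacent. Let $f=\sigma_w-\tau\sigma_w\in H_T^*(\X)$. On the lower set $\Sym_n\setminus\U_{m+1}$, the value $f(v)$ is zero unless $\{a(v),b(v)\}=\{a(w),b(w)\}$. For such $v$, \eqref{eq:GKM} gives
\[
\sigma_w(v)\equiv\sigma_w(\tau v)\equiv(\tau\sigma_w)(v)\pmod{t_1-t_2}.
\]
So $f'=f/(t_1-t_2)$ has polynomial values on this lower set. It satisfies the congruences with modulus $\pm(t_1-t_2)$ because $f'(\tau v)=\tau(f'(v))$, and all the others by Lemma~\ref{lem:flow}(3). Extend $f'$ to a class on $\X$ by Lemma~\ref{lem:flow}(1). Then $f-(t_1-t_2)f'$ is supported on $\U_{m+1}$ and has the same image as $f$ in $H^*(\X)$. This proves \eqref{eq:unipotent}.
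\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By \eqref{eq:theta}, restriction induces an equivariant homomorphism of graded rings $\rho:\B_s^h\to\prod_i\B_i'$. Moreover, $\rho(f)=0$ if and only if $x_1\cdots x_{s-1}f$ lies in $\bigcap_iG_{s+1,i}=x_1\cdots x_sH^*(\X)$. So $\ker\rho=\langle x_s\rangle$.

It remains to find the image. The dot action permutes the congruences transitively, so we consider only $(i,j)=(1,2)$. (For $n=1$ there are no congruences.) Lemmas~\ref{lem:flow}(2) and~\ref{lem:G} and equation \eqref{eq:intersection}, applied to $\X_1$, give the following for $f\in\B_1'$.
\begin{enumerate}
\item[(a)] The class $x_1\cdots x_{r-1}f$ is a combination of the $\theta_1(\sigma_w)$ with $a(w)=s$ and $b(w)\ge r$.
\item[(b)] We have $f\in J_{12}$ if and only if $x_1\cdots x_{r-1}f$ has an equivariant lift supported on $\{b>h(s)\}$. Equivalently, this class is a combination of the $\theta_1(\sigma_w)$ with $a(w)=s$ and $b(w)>h(s)$.
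\end{enumerate}

We first show that the congruences are necessary. Given $f\in H_T^*(\X)$, let $g$ be the restriction to $\X_1$ of
\[
(f-\tau f)\prod_{k<r}(x_k-x_s).
\]
Suppose that $w(s)=1$ and $b(w)\le h(s)$. If $b(w)<r$, the product over $k$ is divisible by $t_1-t_2$ at $w$. Otherwise $b(w)$ is adjacent to $s$, and $(f-\tau f)(w)$ is divisible by $t_1-t_2$. The congruences defining $H_T^*(\X_1)$ do not involve $t_1$. So substituting $t_2$ for $t_1$ in $g$ gives another class on $\X_1$, with the same image in $H^*(\X_1)$. The new class is supported on $\{b>h(s)\}$. Since $x_s=0$ in $H^*(\X_1)$, statement (b) gives $(f-\tau f)|_{\X_1}\in J_{12}$.

Conversely, suppose that $(f_1,\dots,f_n)$ satisfies the congruences. Choose $g_i\in G_{s,i}$ with $\theta_i(g_i)=x_1\cdots x_{r-1}f_i$. Statement (a) for $\tau f_2$ shows that $\tau g_2\in H(\U)$, so $\tau g_2-g_2\in N$ by Lemma~\ref{lem:two}(2). Statement (b) for $f_1-\tau f_2$ and Lemma~\ref{lem:two}(1) show that $g_1-\tau g_2\in N$. Hence $g_1-g_2\in N$, and by symmetry
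\[
g_i-g_j\in(G_{s+1,i}+G_{s+1,j})_\Q\qquad\text{for all }i\ne j.
\]
Lemma~\ref{lem:glue} provides $g\in H^*(\X)$ with $g-g_i\in G_{s+1,i}$ for all $i$. Then $g\in\bigcap_iG_{s,i}$, so $g=x_1\cdots x_{s-1}f$ for some $f$ by \eqref{eq:intersection}. By \eqref{eq:theta}, $\rho(f)=(f_1,\dots,f_n)$.
\end{proof}

\begin{remark}
The map $\rho$ is restriction to $n$ subvarieties of $\Y_s\setminus\Y_{s+1}$. A flag in $\Y_s\cap\{e_i\in V_s\}$ is determined by its image in $\C^n/\langle e_i\rangle$. For $a\ge r$, the condition $\mathsf SV_a\subset V_{h(a)}$ can be checked modulo $e_i$. For $a<r$, one also needs $V_a$ to be killed by $\xi\circ(\mathsf S-\gamma_i)$, a covector of full support on $\C^n/\langle e_i\rangle$. So $\Y_s\cap\{e_i\in V_s\}$ is a copy of the variety $\Y_{r_s}$ for $h^{(s)}$. Scaling the $i$-th coordinate to zero deforms its inclusion into $\X_i$, which identifies restriction to it with the $i$-th component of $\rho$.
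\end{remark}

\section{A filtration for every regular Hessenberg variety}

Let $X$ be a \textbf{regular} matrix, that is, one with a single Jordan block for each eigenvalue. Let the block sizes be $\mu=(\mu_1,\dots,\mu_\ell)$. The local invariant cycle map is a ring isomorphism
\begin{equation}\label{eq:invariants}
H^*(\Hess(X,h);\Q)\cong H^*(\X;\Q)^{\Sym_\mu};
\end{equation}
see \cite[Theorem 127]{BC} and \cite[Proposition 4.7]{BaC}. It preserves the $x_a$, since they come from the flag variety. Put
\[
\A_s^h(X)=H^*(\Hess(X,h);\Q)/\Ann(x_1\cdots x_{s-1}).
\]
Let $X_k$ be the regular operator induced by $X$ on the quotient of $\C^n$ by its $k$-th eigenline.

\begin{corollary}\label{cor:regular}
We have $\A_s^h(X)\cong H^*(\Y_s;\Q)^{\Sym_\mu}$, and the injections $\times x_s$ filter $H^*(\Hess(X,h);\Q)$ by the rings $\A_s^h(X)$ with $s\le\mathsf p(h)$. The graded piece $\A_s^h(X)/\A_{s+1}^h(X)$ is the subring of
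\[
\prod_{k=1}^{\ell}\A_{r_s}^{h^{(s)}}(X_k)
\]
defined by the congruences of Theorem~\ref{thm:main}(3), one for each pair of distinct eigenvalues.
\end{corollary}

\begin{proof}
Taking $\Sym_\mu$-invariants is exact over $\Q$ and commutes with multiplication by the $x_a$. Apply it to Theorem~\ref{thm:main}. Choose an index $i_k$ in the $k$-th orbit of $\Sym_\mu$ on $[n]$. An invariant element of $\prod_i(\B_i')_\Q$ is the same as a tuple $(f_{i_1},\dots,f_{i_\ell})$ with $f_{i_k}$ fixed by the stabilizer of $i_k$. By \eqref{eq:invariants}, this means $f_{i_k}\in\A_{r_s}^{h^{(s)}}(X_k)$. The congruence for $i,j$ in one orbit holds automatically. Every other pair $(i,j)$ is $\Sym_\mu$-conjugate to some $(i_k,i_{k'})$.
\end{proof}

The injections in \eqref{eq:old} identify the ring $\A_s^h$ of \cite{HHMPT} with $\A_s^h(\mathsf N)$. In that case $\ell=1$, no congruence remains, and we recover $\A_s^h/\A_{s+1}^h\cong\A_{r_s}^{h^{(s)}}$.

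\begin{remark}
Regularity cannot be dropped. If $X$ is not regular and $h=(1,n,\dots,n)$, some component of $\Hess(X,h)$ is a flag bundle over a projectivized eigenspace of positive dimension. Then $x_1\ne0$ although $\mathsf p(h)=1$.
\end{remark}

\section{A formula for the graded characters}

Let $\ch$ denote the graded Frobenius characteristic, with $q^k$ recording cohomological degree $2k$. Write $\hh_\lambda$ and $\pp_m$ for the complete and power sum symmetric functions, and put $[m]_q=(q^m-1)/(q-1)$ for $m\in\Z$.

For $1\le s\le n+1$, let $\Gamma_s$ be $\Gamma$ together with a new vertex $n+1$ joined to $s,\dots,n$. We call $\Gamma_s$ a \textbf{marked graph} of size $n$. Deleting vertices of $[n]$ and renumbering gives another marked graph.

\begin{definition}
A proper colouring $c:[n+1]\to\Z$ of $\Gamma_s$ is \textbf{admissible} if $c(n+1)=0$ and every $a\in[n]$ has a neighbour $b>a$ with $c(b)=c(a)-1$. By \eqref{eq:clique} this neighbour is unique, and we call it the parent of $a$. Also by \eqref{eq:clique}, a vertex of $[n]$ is the parent of at most one vertex. So the numbers $|c^{-1}(1)|,|c^{-1}(2)|,\dots$ are the column lengths of a partition $\lambda(c)$ of $n$. Put
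\[
\wt(c)=\prod\frac{[c(a)-c(b)]_q}{[c(a)-c(b)-1]_q},
\]
where the product is over the edges $a<b$ of $\Gamma_s$ such that $b$ is not the parent of $a$.
\end{definition}

Each factor is positive for $q>0$, since $c(a)-c(b)\notin\{0,1\}$.

\begin{theorem}\label{thm:character}
For $s\in[n]$, with sums over the admissible colourings of $\Gamma_s$,
\[
\ch\B_s^h=\sum_c\wt(c)\,\hh_{\lambda(c)},\qquad \ch\big(\B_s^h/\B_{s+1}^h\big)=\sum_c\frac{\wt(c)}{[c(s)]_q}\,\hh_{\lambda(c)}.
\]
Consequently, as an ungraded representation, $(\B_s^h/\B_{s+1}^h)_\Q$ is a direct sum of Young permutation modules.
\end{theorem}

\begin{example}
Let $h=(2,4,4,5,5)$ and $s=3$. The admissible colourings $(c(1),\dots,c(5))$ are $(5,4,3,2,1)$ and $(4,3,1,2,1)$, of weights $[2]_q[3]_q$ and $q[2]_q$. So $\B_3^h/\B_4^h$ has character $(1+q)(\hh_5+q\hh_{41})$ and rank $12$. Here $r_3=2$ and $h^{(3)}=(2,3,4,4)$, and $\B_2^{h^{(3)}}$ has rank $9$. The graded piece is thus neither one copy of this ring nor the product of five.
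\end{example}

For $C\subset[n]$, let $F_C$ be the characteristic of the dot action for $h|_C$. By \cite{BC,GP}, it is the image under the involution $\omega$ of the chromatic quasisymmetric function of the graph induced on $C$. It follows that $F_C$ is multiplicative over connected components and equals $[m]_q!\,\hh_m$ for a clique of size $m$. Splitting the colours into two alphabets gives, in plethystic notation,
\begin{equation}\label{eq:coproduct}
F_{[n]}[A+B]=\sum_{C\subset[n]}q^{\#\{\text{edges $a<b$ of $\Gamma$}\,\mid\,a\in C,\ b\notin C\}}F_C[A]\,F_{[n]\setminus C}[B].
\end{equation}
We also need the following formula from \cite[Section 7]{SW}. For $|D|=m\ge1$,
\begin{equation}\label{eq:kappa}
\langle F_D,\pp_m\rangle=[m]_q\,\kappa(D),\qquad\kappa(D):=\prod_{a\in D,\ a\ne\max D}\big[\#\{b\in D\mid a<b\le h(a)\}\big]_q.
\end{equation}
(Reversing the vertex order does not change $F_D$, so one may count either larger or smaller neighbours.)

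Let $G$ be a marked graph and $C\subset[n]$. Among the edges $a<b$ of $G$, let $u(C)$ count those with $a\in C$, $b\notin C$, and let $d(C)$ count those with $a\notin C$, $b\in C$. Define
\[
\Phi_G(A,B)=\sum_{C\subset[n]}q^{u(C)}F_C[A]\,F_{[n]\setminus C}[B].
\]

\begin{lemma}\label{lem:Phi}
We have $(\ch\B_s^h)[Z]=\Phi_{\Gamma_s}\big(-\frac Z{1-q},\frac Z{1-q}\big)$.
\end{lemma}

\begin{proof}
We work over $\Q$. By \eqref{eq:decomposition}, $H_T^*(\X)=H_T^*(E)=\bigoplus_JM_J\otimes\Q[t]$. Let $L_i$ be the kernel of restriction to $\pi^{-1}(O_{\{i\}})$. Then
\[
L_i=\bigoplus_{J\ni i}M_J\otimes t_i\Q[t]\ \oplus\ \bigoplus_{J\not\ni i}M_J\otimes\Q[t].
\]
The target of this restriction is the cohomology of $Z^{s,i}$, equivariant for the stabilizer of $e_i^*$. Because $Z^{s,i}$ has an affine paving, a class there is determined by its values at the fixed points. So also
\[
L_i=\{f\mid t_i\text{ divides }f(w)\text{ whenever }w^{-1}(i)\ge s\},
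\]
and the dot action permutes the $L_i$. Put $L_I=\bigcap_{i\in I}L_i$. Signed inclusions give an $\Sym_n$-equivariant complex whose $k$-th term is $\bigoplus_{|I|=k}L_I\otimes\bigwedge^k\Q^I$. Its $J$-th summand is $M_J$ tensored with the two-term complexes $t_i\Q[t_i]\to\Q[t_i]$ for $i\in J$ and $\Q[t_i]\xrightarrow{=}\Q[t_i]$ for $i\notin J$. Therefore it resolves $M_{[n]}=H^*(\Y_s)=\B_s^h$.

We compute the character of $L_I$ for $I=[k]$. Let $L_I^m$ consist of the elements of $L_I$ supported on the $w$ for which $w^{-1}(I)$ has sum at most $m$. For a $k$-set $C$ with sum $m$, let $\delta_C=\prod(x_a-x_b)$ over the edges counted by $u(C)$, where $x_{n+1}=0$. If $f\in L_I^m$ and $w(C)=I$, then $\delta_C(w)$ divides $f(w)$. By Lemma~\ref{lem:flow}(3), division by the $\delta_C$ gives an $\Sym_k\times\Sym_{n-k}$-equivariant injection
\[
L_I^m/L_I^{m-1}\to\bigoplus_CH_T^*\big(\Hess(\mathsf S',h|_C)\times\Hess(\mathsf S'',h|_{[n]\setminus C})\big),
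\]
where $\mathsf S',\mathsf S''$ are the diagonal blocks of $\mathsf S$ of sizes $k,n-k$.

This map is onto. Indeed, for $w(C)=I$, the set $\{(V_\bullet,\eta)\in E\mid V_\bullet\in C_w,\ \eta(e_1)=\dots=\eta(e_k)=0\}$ is a vector bundle over $C_w$. The class of its closure lies in $L_I$ and is supported on $\{v\le w\}$. Its value at $w$ is $\pm\delta_C(w)\prod(t_{w(a)}-t_{w(b)})$, over the edges $a<b$ inside $C$ or inside $[n]\setminus C$ with $w(a)<w(b)$. The images of these classes span the target, by the proof of Lemma~\ref{lem:flow} with the order reversed.

The equivariant cohomology for $h|_C$ has characteristic $F_C[Z/(1-q)]$. Take the alternating sum over the complex, using $(-1)^k(\omega f)[Z]=f[-Z]$ for $f$ of degree $k$.
\end{proof}

To evaluate this expression, we attach a rational function to each marked graph. The specializations below are borrowed from the theory of Feigin--Odesskii algebras \cite{FHHSY}, and the nested contours from \cite{BoC}. With $z_{n+1}=1$, put
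\[
\zeta(z,z')=\frac{q(z-z')}{z-qz'},\qquad\Omega_G=\prod_{\text{edges $a<b$ of $G$}}\zeta(z_a,z_b),\qquad\Psi_G=\sum_{w\in\Sym_n}\Omega_G(z_{w(1)},\dots,z_{w(n)}).
\]
Note that $\zeta(q^ez,z)=[e]_q/[e-1]_q$ for $e\ne1$. If $\Psi$ is a linear combination of the $\Psi_G$ of size $n$ and $m\in[n]$, define
\[
R_m\Psi=\Big(\Psi\cdot\prod_{i=1}^{m-1}\zeta(z_{i+1},z_i)^{-1}\Big)\Big|_{z_1=qy,\ z_2=q^2y,\ \dots,\ z_m=q^my}.
\]

\begin{lemma}\label{lem:poles}
The function $R_m\Psi_G$ is well defined, and
\begin{equation}\label{eq:limits}
\lim_{y\to\infty}R_m\Psi_G=\sum_{|D|=m}\kappa(D)q^{u(D)}\Psi_{G\setminus D},\qquad\lim_{y\to0}R_m\Psi_G=\sum_{|D|=m}\kappa(D)q^{d(D)}\Psi_{G\setminus D},
\end{equation}
where $D\subset[n]$ and the right sides use $z_{m+1},\dots,z_n$. As a function of $y$, it has at most simple poles at $y=1$, $y=z_j$ and $y=q^{-m-1}z_j$ for $m<j\le n$, and no other poles.
\end{lemma}

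\begin{proof}
In a term of $\Psi_G$, let $v_i$ be the vertex carrying $z_i$. The only factors that become infinite under the substitution are the $\zeta(z_{i+1},z_i)$ with $i<m$. So the term has a well-defined specialization, which is zero unless $v_1>\dots>v_m$ is a path in $G$. In that case put $D=\{v_1,\dots,v_m\}$. A vertex of $D$ with $k\ge1$ larger neighbours in $D$ contributes $\prod_{e=2}^k[e]_q/[e-1]_q=[k]_q$ from those edges. Thus the edges inside $D$ contribute $\kappa(D)$. Sets that do not form such a path have $\kappa(D)=0$. Now \eqref{eq:limits} follows, since $\zeta(z,z')$ tends to $q$ as $z/z'\to\infty$ and to $1$ as $z/z'\to0$.

Let $v\notin D$ carry the variable $z$, and suppose that $j$ elements of $D$ exceed $v$. The neighbours of $v$ in $D$ are $v_{k+1},\dots,v_l$ for some $k\le j\le l$. These edges contribute the telescoping product
\[
q^{j-k}\,\frac{z-q^{k+1}y}{z-q^{j+1}y}\cdot\frac{z-q^ly}{z-q^jy}.
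\]
So all poles are simple. If $j=0$, which includes $v=n+1$, the only possible pole is $z=y$. If $j=m$, it is $z=q^{m+1}y$.

If $0<j<m$, then $k<j<l$ by \eqref{eq:clique}. There is a pole at $z=q^iy$ exactly when $i\in\{j,j+1\}$ and $k+1<i<l$. Equivalently, $1<i<m$ and $v_{i-1}>v>v_{i+1}$ is a path. Exchanging $v$ and $v_i$ pairs off the terms with this property. Paired terms share the factor $\zeta(z,q^{i-1}y)\zeta(q^{i+1}y,z)$. The edge between $v$ and $v_i$ gives $\zeta(z,q^iy)$ in one term and $\zeta(q^iy,z)$ in the other, and their ratio is $-1$ at $z=q^iy$. The remaining factors are regular and agree there. Hence the residues cancel.
\end{proof}

\begin{lemma}\label{lem:relations}
Let $G$ range over the marked graphs of size $n$, and let $\beta_G\in\Q(q)$. If $\sum\beta_G\Phi_G=0$, then $\sum\beta_G\Psi_G=0$.
\end{lemma}

\begin{proof}
We induct on $n$; for $n=0$ both functions are $1$. Let $\pp_m^\perp$ be the adjoint of multiplication by $\pp_m$. By \eqref{eq:coproduct} and \eqref{eq:kappa}, applying it to $\Phi_G$ in the alphabet $A$, respectively $B$, gives
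\[
[m]_q\sum_{|D|=m}\kappa(D)q^{u(D)}\Phi_{G\setminus D},\qquad\text{respectively}\qquad[m]_q\sum_{|D|=m}\kappa(D)q^{d(D)}\Phi_{G\setminus D}.
\]
Put $\Psi=\sum\beta_G\Psi_G$. By \eqref{eq:limits} and induction, every $R_m\Psi$ vanishes at $y=0$ and at $y=\infty$.

We show that $R_m\Psi=0$ by descending induction on $m$. If $m<n$, the residue of $R_m\Psi$ at $z_{m+1}=q^{m+1}y$ is a multiple of $R_{m+1}\Psi=0$. Since $\Psi$ is symmetric, the residue at $z_{m+1}=y$ is a multiple of $R_{m+1}\Psi$ evaluated at $y/q$, and the same holds for $z_{m+2},\dots,z_n$. For $m=n$ these poles do not arise. So by Lemma~\ref{lem:poles}, $R_m\Psi$ has at most one simple pole on the projective $y$-line. It has two zeros, so it vanishes. Taking $m=1$ gives $\Psi=0$.
\end{proof}

Let $W_G=\sum_c\wt(c)\hh_{\lambda(c)}$, summed over the admissible colourings of $G$.

\begin{lemma}\label{lem:contour}
If $\sum\beta_G\Psi_G=0$, then $\sum\beta_GW_G=0$.
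\end{lemma}

\begin{proof}
It suffices to treat real $q>1$ at which all $\beta_G$ are defined. For any $c:[n]\to\Z_{>0}$ and small $\varepsilon_a>0$, put
\[
I_G(c)=\oint\cdots\oint\Omega_G\prod_{a=1}^n\frac{dz_a}{2\pi\sqrt{-1}\,(q-1)z_a},\qquad|q^{-c(a)}z_a-1|=\varepsilon_a.
\]
Set $c(n+1)=\varepsilon_{n+1}=0$. We require $\varepsilon_a>\varepsilon_b$ for each edge $a<b$ with $c(a)=c(b)+1$. Such contours avoid the poles, and the allowed radii form a convex set, so the integral does not depend on them.

First take $\varepsilon_1>\dots>\varepsilon_n$ and integrate in the order $z_n,\dots,z_1$. Suppose that the steps before $z_a$ gave a nonzero result, set $z_b=q^{c(b)}$ for $b>a$, and showed that $c$ is proper on these vertices. The factors $\zeta(z_{a'},z_a)$ with $a'<a$ are holomorphic in the $z_a$-disc. The larger neighbours of $a$ have distinct colours. So the integral over $z_a$ vanishes unless one of them has colour $c(a)-1$ and none has colour $c(a)$. In that case there is a simple pole. Taking its residue deletes the factor of the parent edge and sets $z_a=q^{c(a)}$. Thus $I_G(c)=\wt(c)$ if $c$ is admissible, and $I_G(c)=0$ otherwise.

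Next take $\varepsilon_a=c(a)\varepsilon$. The contour of each variable now depends only on its colour. So the sum of $I_G(c')$ over the distinct rearrangements $c'$ of $c$ is the corresponding integral of $\Psi_G$, divided by the order of the stabilizer of $c$. Each coefficient of $W_G$ is therefore the value at $\Psi_G$ of a linear functional independent of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
For partitions $\mu,\nu$ with $|\mu|+|\nu|=n$, take consecutive disjoint cliques of sizes $\mu_1,\mu_2,\dots,\nu_1,\nu_2,\dots$, and join $n+1$ to the last $|\nu|$ vertices. Call this marked graph $G(\mu,\nu)$, and let $\beta=\prod_i[\mu_i]_q!\prod_i[\nu_i]_q!$. By \eqref{eq:coproduct},
\[
\Phi_{G(\mu,\nu)}=\beta\,\hh_\mu[A+B]\,\hh_\nu[qA+B].
\]
Over $\Q(q)$ these span the symmetric functions of total degree $n$ in two alphabets, because $\pp_m[A]$ and $\pp_m[B]$ are linear combinations of $\pp_m[A+B]$ and $\pp_m[qA+B]$. By Lemmas~\ref{lem:Phi}, \ref{lem:relations} and~\ref{lem:contour}, it suffices to check the first formula, for $1\le s\le n+1$, on these graphs. Lemma~\ref{lem:Phi} gives $0$ if $\mu\neq\emptyset$, and $\beta\hh_\nu$ otherwise. If $\mu\ne\emptyset$, there is no admissible colouring. If $\mu=\emptyset$, there is exactly one. It colours each clique $1,2,\dots$ starting from its largest vertex, and has weight $\beta$ and shape $\nu$. This proves the first formula.

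The admissible colourings of $\Gamma_{s+1}$ are those of $\Gamma_s$ with $c(s)\ge2$, and their weights are multiplied by $[c(s)-1]_q/[c(s)]_q$. The graded piece has character $\ch\B_s^h-q\ch\B_{s+1}^h$, and $1-q[m-1]_q/[m]_q=1/[m]_q$ for $m\ge1$. This gives the second formula. The coefficient of $\hh_\lambda$ in a graded character lies in $\Z[q]$, and here its value at $q=1$ is nonnegative. Since $\hh_\lambda$ is the characteristic of a Young permutation module, the last assertion follows.
\end{proof}

\section{Further directions: permutation modules in each degree}\label{sec:further}

The coefficients of the $\hh_\lambda$ in Theorem~\ref{thm:character} are polynomials in $q$ that are nonnegative for all $q>0$. The individual weights are only rational functions, and our argument does not decide the following.

\begin{question}
Do the coefficients of the $\hh_\lambda$ in $\ch(\B_s^h/\B_{s+1}^h)$ lie in $\Z_{\ge0}[q]$?
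\end{question}

The corresponding statement for $\B_1^h=H^*(\X)$ is the positivity conjecture of Shareshian and Wachs, proved in \cite{OAI}. Since $\ch\B_1^h=\sum_sq^{s-1}\ch(\B_s^h/\B_{s+1}^h)$, a positive answer would refine that theorem.

It would also be interesting to treat other Lie types. Our proof uses the fact that $T$ has finitely many orbits on $(\C^n)^*$, which fails for the standard representations of the symplectic and orthogonal groups.

\end{document}
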